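\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb}
\allowdisplaybreaks

\let\pa\partial
\let\na\nabla
\let\eps\varepsilon
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Singularities for diffusion systems with convex entropy]{Finite-time
singularities for diffusion systems with a uniformly convex entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Smooth solutions to the diffusion system $\pa_tu=\Delta\na\Phi(u)$, with a smooth
and uniformly convex entropy density $\Phi$, are shown to lose their regularity
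in finite time in three or more space dimensions. A solution with three components
may become unbounded, and a bounded solution with one charge and three spin
components may become discontinuous. Both effects also occur, with more components,
for smooth data on the torus. As a consequence, the gradient flow of a smooth
uniformly convex variational integral can form a singularity from smooth data.
The space dimension three is optimal. The examples are obtained by prescribing the
flux variables, in which the differential operator is linear, and by recovering the
entropy afterwards. Its convexity is enforced by an auxiliary component which is
nearly harmonic in the far field.
\end{abstract}

\maketitle

\tableofcontents


\section{Introduction}

Diffusion processes with several conserved quantities often lead to systems in
which the time derivative of each density is the Laplacian of a nonlinear function
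of all densities. Cross-diffusion models in population dynamics and field-free
energy-transport equations for semiconductors \cite{JSZ17,ZaJu15} are of this type.
A maximum principle is usually not available, and one may hope that a convex entropy
can take its place in the regularity theory. The most favorable test case is the
system
\begin{equation}\label{1.eq}
  \pa_t u = \Delta\big(\na\Phi(u)\big), \quad u(x,t)\in\R^N,
\end{equation}
where $x$ varies in $\R^d$ or in the torus $\T^d=(\R/2\pi\Z)^d$, and the entropy
density $\Phi$ belongs to
$$
  \CC_N = \big\{\Phi\in C^\infty(\R^N):\ \lambda I\le D^2\Phi\le\Lambda I
  \mbox{ in }\R^N\mbox{ for some }0<\lambda\le\Lambda\big\}.
$$
The diffusion matrix is symmetric, bounded, and uniformly positive definite. On the
torus, both $\int\Phi(u)dx$ and $\int|\na(\na\Phi(u))|^2dx$ are nonincreasing in
time, and weak solutions are global and unique. All steady states are smooth, since
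$\na\Phi(u)$ is then harmonic. A close relative of \eqref{1.eq} is the system
\begin{equation}\label{1.gf}
  \pa_t W = \diver\big(\na F(DW)\big), \quad W(x,t)\in\R^m,\quad F\in\CC_{md},
\end{equation}
which is the $L^2$ gradient flow of the convex functional $\int F(DW)dx$. The
question whether its solutions stay smooth is the parabolic version of Hilbert's
nineteenth problem for systems.

Scalar equations are covered by the De Giorgi--Nash theory \cite{LSU68}.
Ne\v{c}as and \v{S}ver\'ak \cite{NeSv91} proved that weak solutions to \eqref{1.gf}
have a H\"older continuous gradient if $d=2$, and this carries over to \eqref{1.eq}
(Remark \ref{rem.2d}). In any dimension, Trokhimtchouk \cite{Tro10} showed that
bounded weak solutions to \eqref{1.eq} are smooth if $\Phi$ depends on $|u|$ only.
For general entropies, regularity is known outside a small closed set
\cite{BRZ22,GiSt82,Hyn17}. These results leave open whether smooth data can produce a
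singularity. To our knowledge, no such example has been given for \eqref{1.eq} or
\eqref{1.gf}, in any dimension and for any number of components. The aim of this
paper is to provide examples in the lowest possible dimension.

We work with a change of variables which J\"ungel, Shpartko, and Zamponi \cite{JSZ17}, following
\cite{ZaJu15}, used in the existence analysis of a spin energy-transport model. They
take the quantities under the Laplacian as new unknowns. The differential operator
becomes linear, and the whole nonlinearity is contained in the algebraic relation
between the densities and these \emph{flux variables}. Our first example resembles their splitting of the unknowns
into a scalar part and the modulus and direction of a spin vector. For \eqref{1.eq},
the flux variables are $v=\na\Phi(u)$, and the system reads as
\begin{equation}\label{1.flux}
  \pa_t u = \Delta v, \qquad u = \na\Psi(v),
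\end{equation}
where $\Psi\in\CC_N$ is the Legendre transform of $\Phi$. In \cite{JSZ17}, the
algebraic relation is given and the flux variables are estimated. We proceed in the
opposite direction. We prescribe singular flux variables, compute $u$ from the linear
equation in \eqref{1.flux}, and then look for $\Psi$. For $d=3$, this gives the
following results:

\begin{itemize}
\item Four components: a bounded solution to \eqref{1.eq} becomes discontinuous
at one point.
\item Three components: a radially symmetric solution to \eqref{1.eq} becomes
unbounded at one point.
\item Periodic problem: both singularities arise from smooth data on $\T^3$ if six
more components are allowed.
\item Gradient flows: a smooth solution to \eqref{1.gf} may cease to be continuously
differentiable, and even Lipschitz continuous, in finite time.
\end{itemize}

Section \ref{sec.main} describes these results and compares them with known
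counterexamples. Two lemmas for the construction of the entropy are proved in
Section \ref{sec.ent}, and they are applied in Section \ref{sec.sing} to obtain the
singular solutions in the whole space. Section \ref{sec.per} is devoted to the
periodic problem and Section \ref{sec.gf} to gradient flows.


\section{Main results}\label{sec.main}

The singularity is always placed at $(x,t)=(0,0)$, and the initial time is $t=-1$.
We write
$$
  S = \big(\R^3\times(-\infty,0]\big)\setminus\{(0,0)\}, \qquad Q=\T^3\times[-1,0].
$$
Smoothness on $S$ or $Q$ is understood up to the boundary. All examples extend to
$d>3$ by adding variables on which the solution does not depend, and to more
components by adding decoupled heat equations.

\subsection{Singular solutions in the whole space}

\subsubsection*{Bounded solution: $N=4$.}
We write $u=(u_0,\vec u)\in\R\times\R^3$, like the Pauli components of a spin
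density matrix. There exist an entropy density $\Phi\in\CC_4$, depending on $u_0$ and
$|\vec u|$ only, and a bounded solution $u\in C^\infty(S;\R^4)$ to \eqref{1.eq} such
that
$$
  \vec u(0,t)=0\quad\mbox{for }t<0, \qquad
  \vec u(x,0)=c\,\frac{x}{|x|}\quad\mbox{for }x\neq0,
$$
where $c>0$ (Theorem \ref{thm.bdd}). Thus, the regularity theorem of \cite{Tro10}
fails as soon as the entropy may depend on one scalar variable in addition to the
modulus.

\subsubsection*{Unbounded solution: $N=3$.}
There exist $\Phi\in\CC_3$ and a radially symmetric solution $u\in C^\infty(S;\R^3)$
to \eqref{1.eq} such that
$$
  u(x,t) = -\log\big(|x|^2+|t|\big)\,(1,1,0) + O(1)\quad\mbox{in }S
$$
(Theorem \ref{thm.unb}). Hence, a uniformly convex entropy does not even give an
$L^\infty$ bound. In both examples, $v$ solves the doubly nonlinear system
$\pa_t\na\Psi(v)=\Delta v$, which belongs to the class studied in \cite{Hyn17}, and
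it is singular as well.

The main obstacle is the convexity of $\Psi$. Our profiles trace out a curve in the
space of flux variables, and the linear equation prescribes $\na\Psi$ along this
curve. The relative entropy of \emph{any two} points of the curve has to be positive.
This fails for the component that carries the singularity, since its profile is not
monotone. We therefore add a component whose flux variable increases with
$r=|x|/\sqrt{-t}$ and is subharmonic. It can be given an arbitrarily large amplitude,
so that it dominates the bad terms. For large $r$, it is a constant minus a multiple
of the fundamental solution $1/r$, which is bounded at infinity; here we need
$d\ge3$. This tail would make the entropy degenerate, but it can be switched off on a
logarithmic scale (Lemma \ref{lem.aux}).

Singularities from smooth data are known for linear systems with bounded coefficients
and for general quasilinear systems. They were found by Star\'a, John, and Mal\'y
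\cite{SJM86} and Star\'a and John \cite{StJo95} for $d\ge3$, and by Mooney
\cite{Moo17,Moo21} for $d\ge2$. These are the closest earlier results, and we take the
self-similar ansatz from them. There, a coefficient tensor is fitted to the solution
subject to a pointwise ellipticity condition, and the resulting systems are not of the
form \eqref{1.eq} or \eqref{1.gf}. The strategy to choose the map first and to extend a
convex function from its range afterwards is due to \v{S}ver\'ak and Yan
\cite{SvYa00}, who used it for elliptic problems; also see \cite{MoSa16}.

\subsection{Singularities on the torus}

The above solutions are not constant at spatial infinity, and their restrictions to a
ball have time-dependent boundary values. This is not the cause of the singularity.
There exist $\Phi\in\CC_9$ and smooth initial data on $\T^3$ such that the unique weak
solution to \eqref{1.eq} becomes unbounded in finite time. For some $\Phi\in\CC_{10}$,
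there is a solution that stays bounded and becomes discontinuous
(Theorem \ref{thm.per}).

Cutting off the whole-space solution produces a smooth force. We add six components
of large amplitude which encode the position $(x,t)$, so that the force becomes a
function of the unknowns and can be included in the entropy. The difficulty is that the
modified entropy acts back on the new components. This leads to a nonlinear equation
that seems to lose one derivative, but the loss is confined to an exact differential,
which is harmless. Embedding a given dynamics into a larger structured system is in
the spirit of \cite{Tao17}, and the way we avoid the loss of derivatives resembles
G\"unther's approach to isometric embeddings \cite{Gue89}.

\subsection{Gradient flows of convex functionals}

Passing to potentials, we obtain singular solutions to \eqref{1.gf} with $d=3$
(Theorem \ref{thm.gf}). For $m=4$, the gradient stays bounded, but one component of the
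solution becomes a cone. For $m=9$, the gradient blows up. For $m=27$, it blows up for
smooth periodic data, that is, for the gradient flow of a finite energy on a compact
manifold.

Singular minimizers of uniformly convex functionals were constructed by Ne\v{c}as
\cite{Nec77}, \v{S}ver\'ak and Yan \cite{SvYa00,SvYa02}, and Mooney and Savin
\cite{MoSa16}. They are steady states of \eqref{1.gf} that are singular from the
start, and they do not show that a smooth solution breaks down in finite time. The
nowhere smooth solutions of M\"uller, Rieger, and \v{S}ver\'ak \cite{MRS05} concern
quasiconvex functionals which are not convex.

Our results have some limitations. The functions $\Phi$ and $F$ are constructed for the
purpose, and we make no claim on specific physical models or on the stability of the
singularities. The cases $N=2$ in \eqref{1.eq} and $m=2,3$ in \eqref{1.gf} are not
decided here.


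\section{Construction of the entropy}\label{sec.ent}

\subsection{Self-similar flux variables}

Let $x\in\R^3$, $t<0$, $r=|x|/\sqrt{-t}$, and $\vec s=x/|x|$. For a function $f=f(r)$,
we set $\DD f=f''+2f'/r$. Since $\Delta\vec s=-|\na\vec s|^2\vec s$ and
$|\na\vec s|^2=2/|x|^2$, we have
\begin{equation}\label{3.ss}
  -t\,\pa_t f(r) = \frac r2f', \quad -t\,\Delta f(r) = \DD f, \quad
  -t\,\Delta\big(f(r)\vec s\big) = \bigg(\DD f-\frac{2f}{r^2}\bigg)\vec s.
\end{equation}
For self-similar functions, the linear equation $\pa_tu=\Delta v$ therefore determines
the density from the flux variable by a single integration.

It remains to satisfy $u=\na\Psi(v)$. Let $p(s)$ be a curve of flux variables and
$\xi(s)$ the corresponding curve of densities. If $\xi=\na g(p)$ for some function $g$,
the relative entropy $g(p(s))-g(p(\bar s))-\xi(\bar s)\cdot(p(s)-p(\bar s))$ equals
\begin{equation}\label{3.H}
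  H(s,\bar s) := \int_{\bar s}^s\big(\xi(\tau)-\xi(\bar s)\big)\cdot\dot p(\tau)d\tau.
\end{equation}
This expression involves only $p$ and $\xi$, and it does not depend on the
parametrization.

\subsection{Convex extension from a curve}

The following lemma is a variant of the extension results in
\cite{Gho01,MoSa16,SvYa00}. We prove it for completeness.

\begin{lemma}[Convex extension]\label{lem.ext}
Let $J$ be a compact interval and let $p$, $\xi\in C^\infty(J;\R^2)$ satisfy
\begin{equation}\label{3.cond}
  \dot p\cdot\dot\xi>0\quad\mbox{in }J, \qquad
  H(s,\bar s)>0\quad\mbox{for all }s,\bar s\in J,\ s\neq\bar s.
\end{equation}
Then there exists $g\in\CC_2$ such that $\na g(p(s))=\xi(s)$ for all $s\in J$.
\end{lemma}

\begin{proof}
{\em Step 1: local extension.} We have $\dot p\neq0$, and $p$ is injective because
$H(s,\bar s)+H(\bar s,s)=(\xi(s)-\xi(\bar s))\cdot(p(s)-p(\bar s))$. We extend $p$ and
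$\xi$ smoothly to a slightly larger interval. Let $n(s)$ be a unit normal of the curve
and let $\gamma$ be a primitive of $\xi\cdot\dot p$. In a tubular neighborhood of
$\Gamma=p(J)$, we define
$$
  g_0\big(p(s)+\nu n(s)\big) = \gamma(s)+\nu\,\xi(s)\cdot n(s)+\mu\nu^2.
$$
Then $\na g_0(p)=\xi$ and hence $D^2g_0\,\dot p=\dot\xi$ on $\Gamma$. In the basis
$(\dot p,n)$, the Hessian has the diagonal entries $\dot p\cdot\dot\xi>0$ and $2\mu$, and
the off-diagonal entry $\dot\xi\cdot n$. We fix $\mu$ so large that it is positive
definite on $\Gamma$.

There exist a compact neighborhood $A$ of $\Gamma$ and $c>0$ such that
\begin{equation}\label{3.breg}
  g_0(q)-g_0(\bar q)-\na g_0(\bar q)\cdot(q-\bar q)\ge c|q-\bar q|^2
  \quad\mbox{for }q,\bar q\in A.
\end{equation}
Indeed, for some $\delta>0$, the Hessian is uniformly positive definite in the
$2\delta$-neighborhood of $\Gamma$. By Taylor's formula, this gives \eqref{3.breg} for
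points in the $\delta$-neighborhood with $|q-\bar q|\le\delta$. On $\Gamma\times\Gamma$,
the left-hand side of \eqref{3.breg} equals $H$, so it has a positive minimum over the
pairs with $|q-\bar q|\ge\delta/2$. By continuity, it has a positive minimum over the
pairs in $A\times A$ with $|q-\bar q|\ge\delta$ if $A$ is small enough.

{\em Step 2: global extension.} Let
$$
  g_1(q) = \max_{\bar q\in A}\big(g_0(\bar q)+\na g_0(\bar q)\cdot(q-\bar q)
  +c|q-\bar q|^2\big), \quad q\in\R^2.
$$
By \eqref{3.breg}, $g_1=g_0$ on $A$. The function $g_1-c|q|^2$ is a maximum of affine
functions with bounded slopes, so it is convex and Lipschitz continuous. Therefore, the
standard mollification $g_1^\eps$ of $g_1$ satisfies
$2cI\le D^2g_1^\eps\le C_\eps I$. Let $\zeta$ be a cutoff function that is supported in
the interior of $A$ and equals one near $\Gamma$, and set
$g=g_1^\eps+\zeta(g_0-g_1^\eps)$. The last term tends to zero in $C^2(\R^2)$ as
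$\eps\to0$. Thus, $g\in\CC_2$ for small $\eps$, and $g=g_0$ near $\Gamma$.
\end{proof}

\subsection{The auxiliary component}

The next lemma is the central step. It shows that a pair $(\phi,\chi)$ of a flux variable
and a density only needs to be monotone near $r=0$ and near $r=\infty$. Any behavior in
between can be compensated by one more solution to the linear equation.

\begin{lemma}[Auxiliary component]\label{lem.aux}
Let $\phi$, $\chi\in C^\infty([0,\infty))$, and assume that there are $0<a<b$ and
$c_0$, $C_0>0$ such that
$$
  \phi'\chi'>0\quad\mbox{in }(0,a]\cup[b,\infty), \qquad
  c_0r^{-3}\le|\phi'(r)|,\,|\chi'(r)|\le C_0r^{-3}\quad\mbox{for }r\ge b.
$$
Then there exist $w$, $\beta\in C^\infty([0,\infty))$, vanishing near $r=0$ and constant
for large $r$, such that
\begin{equation}\label{3.w}
  \frac r2\beta' = \DD w,
\end{equation}
and the curves $p=(\phi,w)$, $\xi=(\chi,\beta)$ satisfy $p'\cdot\xi'>0$ in $(0,\infty)$
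and $H(r,\bar r)>0$ for all $r$, $\bar r\in[0,\infty]$ with $r\neq\bar r$.
\end{lemma}

\begin{proof}
{\em Step 1: ansatz.} Let $K>0$ and let $\eta$ be a smooth function with values in
$[0,1]$ that vanishes near zero. We set $w(0)=\beta(0)=0$ and
$$
  w' = \frac{K\eta}{r^2}, \qquad \beta' = \frac{2K\eta'}{r^3}.
$$
Then \eqref{3.w} holds, since $\DD w=r^{-2}(r^2w')'$. Definition \eqref{3.H} becomes
$$
  H(r,\bar r) = \iint_{T(r,\bar r)}k(\sigma,\tau)d\sigma d\tau, \quad
  k(\sigma,\tau) = \chi'(\sigma)\phi'(\tau)
  +2K^2\frac{\eta'(\sigma)\eta(\tau)}{\sigma^3\tau^2},
$$
where $T(r,\bar r)$ is the triangle $\{\bar r<\sigma<\tau<r\}$ if $\bar r<r$ and
$\{r<\tau<\sigma<\bar r\}$ if $r<\bar r$. Moreover, $p'(r)\cdot\xi'(r)=k(r,r)$.

The intervals
$$
  J_1=[0,a], \qquad J_2=[3a/4,b+1], \qquad J_3=[b,\infty]
$$
cover $[0,\infty]$. We call $(r,\bar r)$ a \emph{distant} pair if none of them contains
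both points. In this case, the interval between $r$ and $\bar r$ contains $[3a/4,a]$ or
$[b,b+1]$.

{\em Step 2: choice of the amplitude.} We first take $\eta=\eta_0$, where $\eta_0=0$ in
$[0,a/2]$, $\eta_0'>0$ in $(a/2,b+2)$, and $\eta_0=1$ in $[b+2,\infty)$. The second term
of $k$ is then nonnegative everywhere. The first term is positive in $(0,a]^2$, because
$\phi'$ and $\chi'$ have the same constant sign in $(0,a]$. Hence, $k>0$ in $(0,a]^2$.

On the compact set $J_2^2$, the second term of $k$ is bounded from below by $c_1K^2$ for
some $c_1>0$. Consequently, $k>0$ in $J_2^2$ for large $K$, and there is $c_2>0$,
independent of $K$, such that
$$
  H(r,\bar r)\ge c_2K^2-\|\phi'\|_{L^1(0,\infty)}\|\chi'\|_{L^1(0,\infty)}
  \quad\mbox{for all distant pairs}.
$$
We fix $K$ such that $k>0$ in $J_2^2$ and $H\ge1$ for all distant pairs.

{\em Step 3: switching off the tail.} Let $\theta\in C^\infty(\R;[0,1])$ equal one in
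$(-\infty,1]$ and zero in $[2,\infty)$. For $\delta>0$ with $e^{1/\delta}>b+2$, we now
take
$$
  \eta(r) = \eta_0(r)\,\theta(\delta\log r).
$$
Then $w$ and $\beta$ are constant for large $r$. The kernel $k$ is unchanged in $J_1^2$
and $J_2^2$. As $\delta\to0$, the functions $w'$ and $\beta'$ converge in $L^1(0,\infty)$
to those of Step 2, so $H$ converges uniformly. Thus, $H\ge1/2$ for all distant pairs if
$\delta$ is small.

It remains to consider $J_3$. With $C_1=2K^2\|\theta'\|_{L^\infty}$, we have
$2K^2\eta'(\sigma)\ge-C_1\delta/\sigma$, and therefore
\begin{equation}\label{3.k}
  k(\sigma,\tau)\ge\frac{c_0^2}{\sigma^3\tau^3}-\frac{C_1\delta}{\sigma^4\tau^2}
  \quad\mbox{for }\sigma,\tau\ge b.
\end{equation}
We claim that, for $r$, $\bar r\in J_3$,
\begin{equation}\label{3.tri}
  \iint_{T(r,\bar r)}\frac{d\sigma d\tau}{\sigma^4\tau^2}
  \le2\iint_{T(r,\bar r)}\frac{d\sigma d\tau}{\sigma^3\tau^3}.
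\end{equation}
If $r<\bar r$, this is clear, since $\tau<\sigma$ in $T(r,\bar r)$. If $\bar r<r$, it
follows by integrating the inequality
$$
  \frac{1}{\sigma^4}\int_\sigma^r\frac{d\tau}{\tau^2}
  = \frac{1}{\sigma^4}\bigg(\frac1\sigma-\frac1r\bigg)
  \le\frac{1}{\sigma^3}\bigg(\frac1\sigma+\frac1r\bigg)\bigg(\frac1\sigma-\frac1r\bigg)
  = \frac{2}{\sigma^3}\int_\sigma^r\frac{d\tau}{\tau^3}
$$
over $\sigma\in(\bar r,r)$. If additionally $2C_1\delta<c_0^2$, we conclude from
\eqref{3.k} and \eqref{3.tri} that $k(r,r)>0$ for $r\ge b$ and that $H>0$ for distinct
points of $J_3$. All cases are now covered.
\end{proof}


\section{Singular solutions in the whole space}\label{sec.sing}

\subsection{A bounded solution with a discontinuity}

\begin{theorem}[Discontinuity for four components]\label{thm.bdd}
There exist $\Phi\in\CC_4$, depending on $u_0$ and $|\vec u|$ only, and a bounded solution
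$u=(u_0,\vec u)\in C^\infty(S;\R^4)$ to \eqref{1.eq} such that $u(0,t)=0$ for $t<0$ and
$\vec u(x,0)=c\,x/|x|$ for $x\neq0$, where $c>0$.
\end{theorem}

\begin{proof}
We look for flux variables and densities of the form
\begin{equation}\label{4.ans}
  v = (v_0,\vec v) = \big(w(r),\phi(r)\vec s\big), \qquad
  u = (u_0,\vec u) = \big(\beta(r),\chi(r)\vec s\big).
\end{equation}
By \eqref{3.ss}, the equation $\pa_tu=\Delta v$ is equivalent to \eqref{3.w} and
\begin{equation}\label{4.chi}
  \frac r2\chi' = \DD\phi-\frac{2\phi}{r^2}.
\end{equation}

{\em Step 1: the spin part.} Let $\phi=r\psi$ with a smooth even function $\psi$. The
right-hand side of \eqref{4.chi} equals $r\psi''+4\psi'$, so a solution is the smooth odd
function
$$
  \chi[\psi](r) = 2\psi'(r)+8\int_0^r\frac{\psi'(\sigma)}{\sigma}d\sigma.
$$
We choose two smooth even functions $\psi_0$ and $\kappa$. The first one is positive, with
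$\psi_0=1$ in $[0,1]$ and $\psi_0=r^{-1}+r^{-3}$ in $[2,\infty)$. The second one is
nonincreasing in $[0,\infty)$, with $\kappa=\frac12-r^2$ near zero and $\kappa=0$ in
$[1,\infty)$. Then $\chi[\psi_0]$ is bounded and vanishes in $[0,1]$. The function
$\chi_1=\chi[-\kappa]$ is positive in $(0,\infty)$, equals $20r$ near zero, and is constant
in $[1,\infty)$. For $0<\eps<1$, we set
$$
  \psi(r) = \psi_0(r)-\kappa(r/\eps), \qquad
  \chi(r) = \chi[\psi](r) = \chi[\psi_0](r)+\eps^{-1}\chi_1(r/\eps),
$$
and we fix $\eps$ such that $\eps^{-1}\chi_1(1)>\sup|\chi[\psi_0]|$. Then
\begin{equation}\label{4.pos}
  \phi>0,\ \chi>0\quad\mbox{in }(0,\infty], \qquad \phi'(0)=\frac12, \quad
  \chi'(0)=\frac{20}{\eps^2}.
\end{equation}
For $r\ge2$, we have $r\psi''+4\psi'=-2r^{-2}$ and hence
\begin{equation}\label{4.tail}
  \phi = 1+r^{-2}, \qquad \chi = c+2r^{-2}, \qquad\mbox{where }c=\chi(\infty)>0.
\end{equation}

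{\em Step 2: the charge part.} By \eqref{4.pos} and \eqref{4.tail}, Lemma \ref{lem.aux}
applies and yields $w$ and $\beta$. We extend them evenly and consider $p=(\phi,w)$ and
$\xi=(\chi,\beta)$ for $r\in[-\infty,\infty]$. As a parameter, we use a smooth odd function
$s(r)$ with $s'>0$ and $s=1-r^{-2}$ for large $r$. By \eqref{4.tail}, $p$ and $\xi$ are
affine in $s$ near $s=\pm1$, and $\dot p\cdot\dot\xi=2$ there. So they are smooth on
$[-1,1]$, and $\dot p\cdot\dot\xi>0$ holds everywhere, by Lemma \ref{lem.aux} and
\eqref{4.pos}.

The primitive of $\xi\cdot p'$ is even in $r$. Thus, in terms of the variable $r$,
$$
  H(-r,-\bar r) = H(r,\bar r), \qquad
  H(-r,\bar r) = H(r,\bar r)+2\phi(r)\chi(\bar r).
$$
Together with Lemma \ref{lem.aux} and \eqref{4.pos}, this shows that $H>0$ for all pairs of
distinct points. Lemma \ref{lem.ext} gives $g\in\CC_2$ with $\na g(p)=\xi$. The curves $p$
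and $\xi$ are symmetric, so we may replace $g(q_1,q_2)$ by
$\frac12(g(q_1,q_2)+g(-q_1,q_2))$ and assume that $g$ is even in $q_1$.

{\em Step 3: the entropy.} Let $\Psi(v_0,\vec v)=g(|\vec v|,v_0)$. This function is smooth,
because a smooth function that is even in $q_1$ is a smooth function of $(q_1^2,q_2)$
\cite{Whi43}. For $\vec v\neq0$, the eigenvalues of $D^2\Psi$ are those of $D^2g$ and the
double eigenvalue
$$
  \frac{\pa_1g(|\vec v|,v_0)}{|\vec v|} = \int_0^1\pa_1^2g(\sigma|\vec v|,v_0)d\sigma.
$$
Hence, $\Psi\in\CC_4$, and the functions \eqref{4.ans} satisfy $u=\na\Psi(v)$. The Legendre
transform $\Phi$ of $\Psi$ belongs to $\CC_4$, has the same symmetry, and satisfies
$v=\na\Phi(u)$. So $u$ solves \eqref{1.eq}.

The solution is bounded. It is smooth for $t<0$, since $\chi$ is odd and $\beta$ vanishes
near zero, and $u(0,t)=0$. For large $r$, the component $u_0$ is constant and
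$$
  \vec u(x,t) = \bigg(c-\frac{2t}{|x|^2}\bigg)\frac{x}{|x|}.
$$
This proves the smoothness on $S$ and the formula at $t=0$.
\end{proof}

\begin{remark}\rm
If $\sigma_0$ is the unit matrix and $\vec\sigma$ the vector of the Pauli matrices, then
$u_0\sigma_0+\vec u\cdot\vec\sigma$ is a Hermitian matrix with eigenvalues
$u_0\pm|\vec u|$. It is positive definite after adding a constant to $u_0$ and translating
$\Phi$ accordingly. Theorem \ref{thm.bdd} therefore concerns a spin density matrix whose
entropy depends only on the spin-up and spin-down densities. The term
$-2\phi/r^2$ in \eqref{4.chi} comes from $-|\vec v||\na\vec s|^2\vec s$. In \cite{JSZ17},
the sign of this term helps to confine the flux variables to a cone. Here, it makes $\chi'$
comparable to $\phi'$ at infinity, which is needed for the uniform convexity.
\qed
\end{remark}

\subsection{An unbounded solution}

In the second example, the role of the spin direction is played by a component that grows
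logarithmically. It is coupled to the other components through a quadratic term in $\Psi$.

\begin{theorem}[Blow-up for three components]\label{thm.unb}
There exist $\Phi\in\CC_3$ and a radially symmetric solution $u\in C^\infty(S;\R^3)$ to
\eqref{1.eq} such that $u(x,t)+\log(|x|^2+|t|)\,(1,1,0)$ is bounded in $S$.
\end{theorem}

\begin{proof}
We use the variable $\rho=r^2$, for which $\frac r2\pa_r=\rho\pa_\rho$ and
$\DD=4\rho\pa_\rho^2+6\pa_\rho$. In particular, $\DD\rho^j=2j(2j+1)\rho^{j-1}$ and
$\DD\log\rho=2/\rho$.

{\em Step 1: the profiles.} We choose a smooth function $Z$ of $\rho\in[0,\infty)$ such that
$$
  Z = \frac\rho6+\frac{\rho^2}{60}+\frac{\rho^3}{420}\quad\mbox{for small }\rho, \qquad
  Z = -\log\rho+\frac3\rho\quad\mbox{for large }\rho,
$$
and we define $\phi$ and $\chi$ by $\phi(0)=\chi(0)=0$ and
\begin{equation}\label{4.ode}
  \rho\,\pa_\rho\phi = \DD Z-\rho\,\pa_\rho Z-1, \qquad
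  \rho\,\pa_\rho\chi = \DD(\phi-Z).
\end{equation}
For small $\rho$, we have $\DD Z=1+\rho/3+\rho^2/10$, and we find that
$$
  \phi = \frac\rho6+\frac{\rho^2}{30}-\frac{\rho^3}{420}, \qquad
  \phi-Z = \frac{\rho^2}{60}-\frac{\rho^3}{210}, \qquad
  \chi = \frac\rho3-\frac{\rho^2}{10}.
$$
Thus, $\phi$ and $\chi$ are smooth on $[0,\infty)$. For large $\rho$, we have
$\DD Z=-2/\rho+6/\rho^2$, and \eqref{4.ode} gives, with some constants $\phi_\infty$ and
$\chi_\infty$,
$$
  \phi = \phi_\infty-\frac1\rho-\frac{3}{\rho^2}, \qquad
  \chi = \chi_\infty-\frac2\rho+\frac{4}{\rho^2}+\frac{12}{\rho^3}.
$$

{\em Step 2: the entropy.} As functions of $r$, the profiles $\phi$ and $\chi$ satisfy the
assumptions of Lemma \ref{lem.aux}, which yields $w$ and $\beta$. We parametrize
$p=(\phi,w)$ and $\xi=(\chi,\beta)$ by a smooth function $s(\rho)$ with $\pa_\rho s>0$ such
that $s=\rho$ near zero and $s=1-1/\rho$ for large $\rho$. The curves are smooth on $[0,1]$,
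and $\dot p\cdot\dot\xi$ equals $1/18$ at $s=0$ and $2$ at $s=1$. Hence, \eqref{3.cond}
holds, and Lemma \ref{lem.ext} gives $g\in\CC_2$ with $\na g(\phi,w)=(\chi,\beta)$. The
function
$$
  \Psi(v_1,v_2,v_3) = \frac12(v_1+v_2)^2+g(v_2,v_3)
$$
belongs to $\CC_3$, since $v\mapsto(v_1+v_2,v_2,v_3)$ is a linear isomorphism. Let
$\Phi\in\CC_3$ be its Legendre transform.

{\em Step 3: the solution.} We set
$$
  v = \big(Z-\log(-t),\ \phi,\ w\big), \qquad
  u = \na\Psi(v) = \big(v_1+\phi,\ v_1+\phi+\chi,\ \beta\big).
$$
By \eqref{3.ss}, \eqref{4.ode}, and \eqref{3.w},
\begin{align*}
  -t\,\pa_tu_1 &= \rho\,\pa_\rho Z+1+\rho\,\pa_\rho\phi = \DD Z = -t\,\Delta v_1, \\
  -t\,\pa_tu_2 &= \DD Z+\rho\,\pa_\rho\chi = \DD\phi = -t\,\Delta v_2, \\
  -t\,\pa_tu_3 &= \rho\,\pa_\rho\beta = \DD w = -t\,\Delta v_3.
\end{align*}
So $u$ solves \eqref{1.eq}, and it is smooth for $t<0$. For large $\rho$, we have
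$v_1=-\log|x|^2-3t/|x|^2$, while $\phi$, $\chi$, $w$, and $\beta$ are polynomials in
$t/|x|^2$. This shows that $u\in C^\infty(S;\R^3)$. Finally, these four functions are
bounded, and so is $v_1+\log(|x|^2+|t|)=Z+\log(1+\rho)$.
\end{proof}

\begin{remark}\rm
In both theorems, $\na u$ and $\pa_tu$ are homogeneous of degrees $-1$ and $-2$ under the
parabolic scaling. Hence, $\na u\in L^\infty(-1,0;L^2(B_1))$ and
$\pa_tu\in L^2(B_1\times(-1,0))$, where $B_R$ is the ball of radius $R$ around the origin.
The singularities thus occur in the class of strong solutions.
\qed
\end{remark}


\section{Singularities on the torus}\label{sec.per}

\subsection{Absorbing a force into the entropy}

\begin{proposition}[Removal of a smooth force]\label{prop.force}
Let $\Phi_0\in\CC_N$, and let $f\in C^\infty(Q;\R^N)$ vanish in $B_1\times[-1,0]$. Suppose
that $\tilde u$ is smooth on $Q\setminus\{(0,0)\}$ and solves
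\begin{equation}\label{5.forced}
  \pa_t\tilde u = \Delta\big(\na\Phi_0(\tilde u)+f\big).
\end{equation}
Then there exist $\Phi\in\CC_{N+6}$ and $\tilde y\in C^\infty(Q;\R^6)$ such that
$(\tilde u,\tilde y)$ solves \eqref{1.eq} in $Q\setminus\{(0,0)\}$.
\end{proposition}

\begin{proof}
We regard $Q\subset Q':=\T^3\times[-2,1]$ as subsets of $\T^4$. We write $\pa_4=\pa_t$ and
$D=(\pa_1,\ldots,\pa_4)$, while $\Delta$ remains the spatial Laplacian. The vector field
$\alpha=\sum_i\tilde u_iDf_i$ is smooth on $Q$, since $f$ vanishes near the singular point.
We extend $f$ and $\alpha$ to smooth functions on $\T^4$ in an arbitrary way.

{\em Step 1: coordinates.} The function
$$
  Y^0(x,t) = e^{-t}(\cos x_1,\sin x_1,\cos x_2,\sin x_2,\cos x_3,\sin x_3)
$$
solves the heat equation and embeds $Q'$ into $\R^6$. The vectors
$\pa_1Y^0,\ldots,\pa_4Y^0$ are nonzero and mutually orthogonal. We extend
$R_j=\pa_jY^0/|\pa_jY^0|^2$ smoothly from $Q$ to $\T^4$ and set $Rb=\sum_jb_jR_j$ for
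$b:\T^4\to\R^4$. Then
\begin{equation}\label{5.R}
  Rb\cdot\pa_jY^0 = b_j\quad\mbox{in }Q,\quad j=1,\ldots,4.
\end{equation}

We need two Fourier multipliers on $\T^4$. The first one, $\KK$, has the symbol
$-|k|^2/(\mathrm{i}\tau+|k|^2)$ for $(k,\tau)\in\Z^3\times\Z$ with $k\neq0$, and the symbol
zero for $k=0$. It is bounded on all Sobolev spaces $H^\ell(\T^4)$, and
\begin{equation}\label{5.K}
  \pa_t\KK E = \Delta(\KK E+E).
\end{equation}
The second one, $\Pi$, is the $L^2$ projection of vector fields $z:\T^4\to\R^4$ onto the
orthogonal complement of the gradients $Dh$. By Parseval's identity,
$$
  \|\Pi z\|_{H^4}\le C\sum_{i,j}\|\pa_iz_j-\pa_jz_i\|_{H^3}+C\|z\|_{L^2}.
$$
If $z=E\cdot DG$, that is, $z_j=E\cdot\pa_jG$, then
$\pa_iz_j-\pa_jz_i=\pa_iE\cdot\pa_jG-\pa_jE\cdot\pa_iG$ contains no second derivatives.
Since $H^3(\T^4)$ is an algebra, the bilinear map
$$
  \BB(E,G) = \Pi(E\cdot DG)
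$$
is bounded from $H^4\times H^4$ to $H^4$.

{\em Step 2: correction of the coordinates.} For small $\eps>0$, we solve
\begin{equation}\label{5.b}
  b = \eps\alpha-\BB(Rb,\KK Rb).
\end{equation}
To obtain a smooth solution, we use the parameter trick of Angenent \cite{Ang90}. Let
$R^a$ and $\alpha^a$ be the translates of $R$ and $\alpha$ by $a\in\R^4$. The map
$$
  (b,\eps,a)\mapsto b-\eps\alpha^a+\BB(R^ab,\KK R^ab)
$$
is smooth from $H^4\times\R\times\R^4$ to $H^4$. It vanishes at the origin, where its
derivative with respect to $b$ is the identity. By the implicit function theorem, it has a
unique small zero $b(\eps,a)$ for small $(\eps,a)$, which depends smoothly on $(\eps,a)$,
and $b(0,a)=0$. The operators $\KK$ and $\BB$ commute with translations, so by uniqueness,
$b(\eps,a)$ is the translate of $b:=b(\eps,0)$ by $a$. Differentiating with respect to $a$,
we infer that $b$ is smooth and that $\|b\|_{C^\ell}\le C_\ell\,\eps$ for every $\ell$.

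Set $E=Rb$ and $Y=Y^0+\KK E$ on $Q'$. Then \eqref{5.K} shows that
\begin{equation}\label{5.Y}
  \pa_tY = \Delta(Y+E).
\end{equation}
Let $h$ be the function with zero mean on $\T^4$ such that
$Dh=(I-\Pi)(E\cdot D\KK E)$. It follows from \eqref{5.R} and \eqref{5.b} that
\begin{equation}\label{5.lag}
  E\cdot DY = b+E\cdot D\KK E = \eps\alpha+Dh\quad\mbox{in }Q.
\end{equation}
The functions $E$, $h$, and $Y-Y^0$ are of order $\eps$ in every $C^\ell$ norm.

{\em Step 3: extension to $\R^6$.} For small $\eps$, the map $Y$ embeds $Q'$. There is an
open neighborhood $O$ of $Y^0(Q)$, independent of $\eps$, with the following property.
Every $q\in O$ has a unique nearest point $Y(\pi(q))$ on $Y(Q')$, the point $\pi(q)$ lies in
the interior of $Q'$, and $\pi$ is smooth with $C^2$ bounds that are uniform in $\eps$. Let
$\zeta\in C_c^\infty(O)$ equal one near $Y^0(Q)$, and hence near $Y(Q)$ for small $\eps$. We
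define
$$
  \hat f(q) = \zeta(q)f(\pi(q)), \qquad
  \hat h(q) = \zeta(q)\Big(h(\pi(q))+E(\pi(q))\cdot\big(q-Y(\pi(q))\big)\Big).
$$
These functions are smooth on $\R^6$, with $\|\hat f\|_{C^2}\le C$ and
$\|\hat h\|_{C^2}\le C\eps$. In $Q$, we have $\hat f(Y)=f$ and $\hat h(Y)=h$. If $\nu$ is
normal to $Y(Q')$ at a point of $Y(Q)$, then $\na\hat f_i\cdot\nu=0$ and
$\na\hat h\cdot\nu=E\cdot\nu$ at this point. In particular, $\hat f(Y)$ and $\na\hat f(Y)$
vanish in $B_1\times[-1,0]$. Furthermore,
\begin{equation}\label{5.E}
  \eps\sum_{i=1}^N\tilde u_i\na\hat f_i(Y)+\na\hat h(Y) = E
  \quad\mbox{in }Q\setminus\{(0,0)\}.
\end{equation}
Indeed, the normal parts of both sides agree, and the scalar products with $\pa_jY$ agree by
\eqref{5.lag}.

{\em Step 4: the entropy.} Let $\vartheta_1\in C_c^\infty(\R^N;\R^N)$ satisfy
$\vartheta_1(u)=u$ for $|u|\le1$, and set $\vartheta(u)=L\vartheta_1(u/L)$. Here, $L\ge1$ is
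larger than the supremum of $|\tilde u|$ outside $B_1\times[-1,0]$. We define
$$
  \Phi(u,y) = \Phi_0(u)+\frac12|y|^2+\vartheta(u)\cdot\hat f(\sqrt\eps\,y)
  +\frac1\eps\hat h(\sqrt\eps\,y), \qquad \tilde y = \frac{Y}{\sqrt\eps}.
$$
The Hessian of the last two terms of $\Phi$ is bounded by $C(L^{-1}+\sqrt\eps+\eps L)$, with
$C$ independent of $L$ and $\eps$. Choosing first $L$ large and then $\eps$ small, we obtain
$\Phi\in\CC_{N+6}$. Wherever $\hat f(Y)$ or $\na\hat f(Y)$ is nonzero, $\vartheta$ is the
identity near $\tilde u$. Therefore, by \eqref{5.E},
$$
  \na_u\Phi(\tilde u,\tilde y) = \na\Phi_0(\tilde u)+f, \qquad
  \na_y\Phi(\tilde u,\tilde y) = \frac{Y+E}{\sqrt\eps}.
$$
In view of \eqref{5.forced} and \eqref{5.Y}, the pair $(\tilde u,\tilde y)$ solves
\eqref{1.eq}.
\end{proof}

\subsection{The periodic examples}

By a weak solution on $\T^3$, we mean a distributional solution in
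$L^2_{\rm loc}([-1,\infty);L^2(\T^3))\cap C([-1,\infty);H^{-1}(\T^3))$. It exists for all
square integrable initial data, since \eqref{1.eq} is the $H^{-1}$ gradient flow of the convex
functional $\int\Phi(u)dx$ \cite{Bre73}. On any time interval, two solutions of this class with
the same initial data coincide, because their difference has zero mean and
\begin{equation}\label{5.uniq}
  \frac12\frac{d}{dt}\big\|\na\Delta^{-1}(u-\bar u)\big\|_{L^2}^2
  = -\int_{\T^3}\big(\na\Phi(u)-\na\Phi(\bar u)\big)\cdot(u-\bar u)dx\le0.
\end{equation}

\begin{theorem}[Singularities from smooth periodic data]\label{thm.per}
For $N=9$ and for $N=10$, there exist $\Phi\in\CC_N$ and smooth initial data on $\T^3$ at
$t=-1$ such that the weak solution $u$ to \eqref{1.eq} is smooth on $Q\setminus\{(0,0)\}$ and
has the following property:
\begin{itemize}
\item[(i)] for $N=9$, $|u(0,t)|\to\infty$ as $t\nearrow0$;
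\item[(ii)] for $N=10$, $u$ is bounded in $Q$ but has no limit at $(0,0)$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\Phi_0$ and $u^*$ be the entropy density and the solution of Theorem \ref{thm.unb} in
case (i) and of Theorem \ref{thm.bdd} in case (ii), and let $v^*=\na\Phi_0(u^*)$. We cut off
the flux variables. Let $\zeta\in C_c^\infty(B_2)$ equal one in $B_{3/2}$, and define on $\T^3$
$$
  \tilde v = \zeta v^*, \qquad
  \tilde u(x,t) = \zeta(x)u^*(x,-1)+\int_{-1}^t\Delta\tilde v(x,\tau)d\tau, \qquad
  f = \tilde v-\na\Phi_0(\tilde u).
$$
Then $\tilde u$ is smooth on $Q\setminus\{(0,0)\}$ and solves \eqref{5.forced}. For
$x\in B_{3/2}$, we have $\tilde u=u^*$ and $f=0$, so $f$ is smooth on $Q$. Proposition
\ref{prop.force} yields a solution $u=(\tilde u,\tilde y)$ to \eqref{1.eq} with the stated
behavior. By \eqref{5.uniq}, it coincides with the weak solution for $t<0$, and by continuity
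in $H^{-1}$, also at $t=0$.
\end{proof}


\section{Gradient flows of convex functionals}\label{sec.gf}

\begin{theorem}[Singularities for convex gradient flows]\label{thm.gf}
Let $d=3$. In each of the following cases, there exist $F\in\CC_{3m}$ and a solution $W$ to
\eqref{1.gf} which is smooth for $-1\le t\le0$, except at the point $(0,0)$:
\begin{itemize}
\item[(i)] $m=4$, $x\in\R^3$, $DW$ is bounded, and $W_1(x,0)=c|x|+\mathrm{const}$ with $c>0$;
\item[(ii)] $m=9$, $x\in\R^3$, and $|DW(0,t)|\to\infty$ as $t\nearrow0$;
\item[(iii)] $m=27$, $x\in\T^3$, and $|DW(0,t)|\to\infty$ as $t\nearrow0$.
\end{itemize}
\end{theorem}

\begin{proof}
{\em Step 1: proof of (ii) and (iii).} Let $u$ solve \eqref{1.eq}, where $D^2\Phi\ge\lambda I$,
and let $v=\na\Phi(u)$. In case (ii), we take the solution of Theorem \ref{thm.unb}. In case
(iii), we take that of Theorem \ref{thm.per}\,(i) and subtract its constant spatial mean,
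translating $\Phi$ accordingly. In both cases, there are smooth functions $\varphi_i$ (radial
or periodic, respectively) with $\Delta\varphi_i=u_i(\cdot,-1)$. The vector fields
$$
  W^i(x,t) = \na\varphi_i(x)+\int_{-1}^t\na v_i(x,\tau)d\tau, \quad i=1,\ldots,N,
$$
are smooth except at $(0,0)$. They are curl-free and satisfy $\diver W^i=u_i$, so that
$\Delta W^i=\na u_i$. For $P=(P^1,\ldots,P^N)$ with $P^i\in\R^{3\times3}$, we define
\begin{equation}\label{6.F}
  F(P) = \Phi(\tr P^1,\ldots,\tr P^N)
  +\frac\lambda2\sum_{i=1}^N\big(|P^i|^2-(\tr P^i)^2\big).
\end{equation}
The function $\Phi(u)-\frac\lambda2|u|^2$ is convex. Hence, $D^2F\ge\lambda I$ and
$F\in\CC_{3m}$ with $m=3N$. Moreover,
$$
  \diver\big(\na_{P^i}F(DW)\big) = \na v_i+\lambda\big(\Delta W^i-\na\diver W^i\big)
  = \na v_i = \pa_tW^i.
$$
So $W=(W^1,\ldots,W^N)$ solves \eqref{1.gf}, and $DW$ blows up because
$u_i=\diver W^i$ does.

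{\em Step 2: proof of (i).} Let $u=(u_0,\vec u)$ and $v=(v_0,\vec v)$ be given by
\eqref{4.ans}. The fields $\vec u$ and $\vec v$ are radial and hence curl-free, so a scalar
potential suffices for the spin part. Let $\varphi$ be smooth with
$\na\varphi=\vec u(\cdot,-1)$, and set
$$
  W_1(x,t) = \varphi(x)+\int_{-1}^t\diver\vec v(x,\tau)d\tau.
$$
Since $\na\diver\vec v=\Delta\vec v=\pa_t\vec u$, we have $\na W_1=\vec u$. We associate to
$u_0$ a radial field $\vec z$ as in Step 1, so that $\diver\vec z=u_0$ and
$\pa_t\vec z=\na v_0$. For $t<0$, it is given by
$$
  \vec z(x,t) = \frac{x}{|x|^3}\int_0^{|x|}\sigma^2\beta\bigg(\frac{\sigma}{\sqrt{-t}}\bigg)
  d\sigma,
$$
which shows that $|D\vec z|\le C\sup|\beta|$. For $q\in\R^3$ and $P\in\R^{3\times3}$, let
$$
  F(q,P) = \Phi(\tr P,q)+\frac\lambda2\big(|P|^2-(\tr P)^2\big).
$$
As before, $D^2F\ge\lambda I$. At $(q,P)=(\na W_1,D\vec z)$, we obtain
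$$
  \diver(\na_qF) = \diver\vec v = \pa_tW_1, \qquad
  \diver(\na_PF) = \na v_0 = \pa_t\vec z.
$$
Thus, $W=(W_1,\vec z)$ solves \eqref{1.gf}. Its gradient is bounded, and
$\na W_1(x,0)=c\,x/|x|$ by Theorem \ref{thm.bdd}.
\end{proof}

\begin{remark}[Optimality of the dimension]\label{rem.2d}\rm
Ne\v{c}as and \v{S}ver\'ak \cite{NeSv91} proved that, for $d=2$ and $F\in\CC_{2m}$, the
gradient of every weak solution to \eqref{1.gf} is locally H\"older continuous. The case $d=1$
follows by adding a dummy variable. The construction in Step 1, with \eqref{6.F}, can be
carried out locally for any weak solution to \eqref{1.eq} and in any dimension. Hence, for
$d\le2$, weak solutions to \eqref{1.eq} are locally H\"older continuous too, and then smooth by
Schauder theory. None of our examples has an analog in these dimensions. In the proof of Lemma
\ref{lem.aux}, the dimension enters through the ansatz $w'=K\eta r^{1-d}$, and $r^{1-d}$ is
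integrable at infinity exactly for $d\ge3$.
\qed
\end{remark}


\end{document}
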